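\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\labelenumi{{\rm(\roman{enumi})}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Pointwise and Lipschitz Approximability Results for metric-valued
Sobolev maps on Gaussian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
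\maketitle

\begin{abstract}
Sobolev maps from a Gaussian space into a metric space are considered.
For $1<p<\infty$, a map whose gradient is bounded by $g\in L^p$ is shown to
satisfy the pointwise inequality of Haj\l asz, with a function of $L^p$ norm at
most $C_p\|g\|_p$. The constant depends neither on the dimension, nor on the
covariance, nor on the target. In particular, every such map on the Wiener space
is Lipschitz outside a set of arbitrarily small measure. The proof joins two
coupled Gaussian vectors by a random curve with Gaussian marginals, and controls
the overlap of the curves that belong to different scales. Quantitative estimates
follow for flows of vector fields whose derivative is integrable in operator norm.
\end{abstract}

\noindent{\bf AMS subject classifications.} 46E36, 28C20, 60H07, 34G20.

\section{Introduction}

This paper concerns the pointwise inequality
\begin{equation}\label{E:main}
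d(u(x),u(y))\le |x-y|\,\big(G(x)+G(y)\big),\qquad \|G\|_{p}\le C\|g\|_{p},
\end{equation}
for a map $u$ with values in a metric space and with gradient bounded by $g$.
We establish it for Gaussian measures in finite and infinite dimension, with a
constant $C$ that depends only on $p\in(1,\infty)$.

The basic example is a real function on $\RR^n$. There one takes for $G$ the
maximal function of $|\nabla u|$, multiplied by a constant that depends on $n$.
Since $u$ is Lipschitz on the sublevel sets of $G$, one obtains the Lusin-type
approximation of \citet{Liu} and \citet{AcerbiFusco}. \citet{Hajlasz} turned
\eqref{E:main} into a definition of Sobolev spaces, and \citet{CDL} based on it
their quantitative theory of flows. Sobolev maps with values in a metric space go
back to \citet{Ambrosio90} and \citet{Reshetnyak}. On doubling spaces with a
suitable Poincar\'e inequality the maximal function argument applies to them as
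well, whatever the target \citep{HKST}.

Gaussian measures are not doubling, and that argument does not survive the limit
$n\to\infty$. \citet{ABT} found another one, which gives \eqref{E:main} for real
functions on the Wiener space and on Gaussian Hilbert spaces; see also
\citet{Shaposhnikov} for gradients in $L\log L$. It extends to Hilbert-valued maps
when $g$ is the \emph{Hilbert--Schmidt} norm of the derivative. Their function $G$
is built from the square root of the Ornstein--Uhlenbeck operator applied to $u$,
and it is estimated by Riesz transforms. It therefore depends on $u$ itself and
not only on $g$, and the method needs a target in which Riesz transforms are
bounded.

This leaves two questions which, to our knowledge, have remained open. One is
whether \eqref{E:main} holds on the Wiener space for a general target, such as
$\ell^\infty$. The other is whether, for a Hilbert target, it holds with the
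\emph{operator} norm of the derivative. That is the norm which measures Lipschitz
constants, and it can be finite when the Hilbert--Schmidt norm is infinite almost
everywhere. We answer both questions affirmatively. We also obtain \eqref{E:main}
for the Lebesgue measure with a constant independent of $n$ and of the target, and
we extend the estimates of Crippa and De Lellis to infinite-dimensional vector
fields with derivative integrable in operator norm.

\section{Statement of the problem and main results}

Let $E=\RR^{\mathbb N}$ and $\gamma=\bigotimes_k N(0,c_k)$, where the variances
$c_k>0$ are arbitrary. For $x\in E$ let $|x|\in[0,\infty]$ be the $\ell^2$ norm.
The choice $c_k=1$ is an abstract Wiener space written in coordinates, and
$|\cdot|$ is then the Cameron--Martin norm. The choice $\sum c_k<\infty$ is a
Gaussian measure on a Hilbert space, with the norm of that space
\citep{Bogachev}. We also allow $E=\RR^n$.

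A function $v\in L^p(\gamma)$ belongs to $W^{1,p}(\gamma)$ if there is
$\nabla v=(\partial_kv)_k\in L^p(\gamma;\ell^2)$ such that
$$
\int v\,\big(\partial_k\psi-c_k^{-1}x_k\psi\big)\,d\gamma=-\int\psi\,\partial_kv\,d\gamma
$$
for all $k$ and all \emph{test functions} $\psi$. These are the smooth functions
of finitely many coordinates that are bounded together with their derivatives.

Let $(\cN,d)$ be a separable metric space and $u:E\to\cN$ a Borel map. We call
$g\in L^p(\gamma)$ a \emph{gradient bound} for $u$ if there are $1$-Lipschitz
functions $\varphi_i:\cN\to\RR$, $i\in\mathbb N$, such that
\begin{equation}\label{E:def}
d(z,z')=\sup_i|\varphi_i(z)-\varphi_i(z')|,\qquad
\varphi_i\circ u\in W^{1,p}(\gamma),\qquad
|\nabla(\varphi_i\circ u)|\le g\ \text{ a.e.}
\end{equation}
The usual definition imposes the last two conditions on every bounded
$1$-Lipschitz function, and so it implies \eqref{E:def}.

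For instance, let $u\in L^p(\gamma;\ell^2)$ have components $u^i$ in
$W^{1,p}(\gamma)$, and let $\|Du\|$ be the operator norm of the matrix
$(\partial_ku^i)$. Taking linear $\varphi_i$, we see that $\|Du\|$ is a gradient
bound as soon as it lies in $L^p(\gamma)$. On the Wiener space this applies to
$u(x)=v(x)\,(2^{-k}\sin(2^kx_k))_k$ for any $v\in W^{1,p}(\gamma)$, although $Du$
fails to be compact almost everywhere on $\{v\ne0\}$.

\begin{theorem}\label{T:truncation}
For each $1<p<\infty$ there is a constant $C_p$, depending only on $p$, with the
following property. If $g\in L^p(\gamma)$ is a gradient bound for $u:E\to\cN$ and
$\lambda>0$, then there is a Borel set $S_\lambda\subset E$ such that
$$
\gamma(S_\lambda)\le \frac{C_p}{\lambda^p}\int(g-\lambda)_+^p\,d\gamma
\qquad\text{and}\qquad
d(u(x),u(y))\le C_p\lambda\,|x-y|\quad\text{for all }x,y\notin S_\lambda .
$$
\end{theorem}

\begin{theorem}\label{T:pointwise}
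Let $1<p<\infty$ and let $u:E\to\cN$ be Borel.
\begin{enumerate}
\item If $g\in L^p(\gamma)$ is a gradient bound for $u$, then there are a null set
$S$ and a function $G\ge0$ with $\|G\|_p\le C_p\|g\|_p$ such that
\begin{equation}\label{E:hajlasz}
d(u(x),u(y))\le|x-y|\,\big(G(x)+G(y)\big)
\quad\text{whenever }x,y\notin S,\ |x-y|<\infty .
\end{equation}
The constant $C_p$ depends only on $p$.
\item Conversely, if \eqref{E:hajlasz} holds with $0\le G\in L^p(\gamma)$ and
$\gamma(S)=0$, then $2G$ is a gradient bound for $u$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:lebesgue}
Assertion {\rm(i)} holds, with the same constant, for the Lebesgue measure on
$\RR^n$, when $W^{1,p}(\gamma)$ is replaced by $W^{1,p}_{\rm loc}(\RR^n)$ in
\eqref{E:def}.
\end{corollary}

It is well known that (i) fails for $p=1$, already on the line. If $u=0$ on
$(-\infty,0]$ and $u(x)=1/|\log x|$ on $(0,1/2)$, then $u'$ is integrable near $0$,
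while $G(x)+G(-x)\ge 1/(2x|\log x|)$ is not. We do not decide whether the weak form
in Theorem \ref{T:truncation} holds for $p=1$ and all targets.

Let us explain the proof. By duality it suffices to show that every coupling
$(X,Y)$ of $\gamma$ with itself gives small mass to the pairs that violate the
Lipschitz bound. Since only $g$ is at our disposal, we have to integrate it along
a curve from $X$ to $Y$. Straight segments are useless, because their laws may
concentrate where $g$ is large. For independent $X$ and $Y$, Maurey and Pisier use
the arc $X\cos\theta+Y\sin\theta$, each point of which has law $\gamma$
\citep{Pisier}. In Section \ref{S:interp} we construct a curve with this property
for an arbitrary coupling, with speed comparable to $|X-Y|$ in $L^q$. It is a
generalized incompressible flow in the sense of \citet{Brenier}. In a fixed
dimension, bounds for the action of such flows in terms of the displacement go
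back to \citet{Shnirelman}.

One such curve takes care of the pairs with $|X-Y|$ of one given order of
magnitude. The remaining difficulty is that the curves of many different scales
could all cross the same small set. Section \ref{S:approx} excludes this by a
stopping time argument.

We turn to flows. Let $p'=p/(p-1)$ and let $b:(0,T)\times E\to\ell^2$ be Borel,
with $\int_0^T\|b_t\|_p\,dt<\infty$. Following \citet{AF}, a \emph{regular flow}
of $b$ with constant $\kappa$ is a Borel map $\Phi:[0,T]\times E\to E$ such that
$$
\Phi_t(x)=x+\int_0^tb_s(\Phi_s(x))\,ds\qquad\text{for all }t\in[0,T],
\text{ for $\gamma$-a.e. }x,
$$
and such that each measure $(\Phi_t)_\#\gamma$ has a density of norm at most
$\kappa$ in $L^{p'}(\gamma)$.

\begin{theorem}\label{T:flows}
Let $1<p<\infty$. Suppose that for a.e.\ $t$ the components of $b_t$ belong to
$W^{1,p}(\gamma)$, and that $I=\int_0^T\big\|\,\|Db_t\|\,\big\|_p\,dt<\infty$.
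Let $\Phi$ be a regular flow of $b$ with constant $\kappa$.
\begin{enumerate}
\item For each $L>0$ there is a set $S$ with $\gamma(S)\le C_p\kappa I/L$ such that
$$
e^{-L}|x-y|\le|\Phi_t(x)-\Phi_t(y)|\le e^L|x-y|
\qquad\text{for all }x,y\notin S,\ t\in[0,T].
$$
\item If $\bar\Phi$ is a regular flow with constant $\kappa$ of a field $\bar b$,
and $\int_0^T\|b_t-\bar b_t\|_p\,dt\le\varepsilon$ with $\varepsilon>0$, then
$$
\int\min\Big(1,\sup_t|\Phi_t-\bar\Phi_t|\Big)\,d\gamma
\le\frac{\kappa\,(1+C_pI)}{\log(1+1/\varepsilon)} .
$$
In particular the regular flow of $b$ is unique.
\end{enumerate}
\end{theorem}

No assumption is made here on the divergence of $b$. \citet{AF} prove existence
and uniqueness of regular flows under a Hilbert--Schmidt bound on the symmetric
derivative. The commutator estimate of \citet{AT} needs only a bound of operator
type. Both works make assumptions on the divergence, and neither gives a rate.
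The rate in (ii) was obtained by \citet{ABT} under a Hilbert--Schmidt bound.

\section{Interpolation results}\label{S:interp}

In this section $\gamma=N(0,Q)$ on $\RR^n$, with $Q$ positive definite. We fix
$1<q<\infty$, write $\|\cdot\|_q$ for the norm of $L^q(\PP)$, and denote by $C$
constants that depend only on $q$.

Let $X$ and $Y$ have law $\gamma$, with an arbitrary joint law, and let $\zeta$ be
a bounded real random variable. Put
$$
D=Y-X,\qquad J=(D,\zeta),\qquad \xi=(X,J).
$$
Let $B=(B^1,B^2,B^3)$ be a standard Brownian motion in
$\RR^n\times\RR^n\times\RR$, independent of $\xi$. For parameters
$(t,\eta)\in[0,1]^2$ we define
$$
M=X+tD,\qquad a=(M,\eta J),\qquad y_s=sa+B_s\quad(s\ge0).
$$
Thus $y=(y^1,y^2,y^3)$ is a noisy observation of $M$, accompanied by an observation
of $J$ of strength $\eta$. Let $(\cF_s)$ be the augmented filtration of $y$. For
functions $F,F'$ of $\xi$ with polynomial growth, set
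\begin{equation}\label{E:bracket}
\av{F}(s,y)=\frac{\EE\big[F\,e^{y\cdot a-s|a|^2/2}\big]}{\EE\big[e^{y\cdot a-s|a|^2/2}\big]},
\qquad \Cov(F,F')=\av{F\otimes F'}-\av F\otimes\av{F'} .
\end{equation}
Since $\xi$ has all exponential moments, these expressions are smooth in
$(t,\eta,s,y)$, and $\partial_{y_k}\av F=\Cov(F,a_k)$. A subscript $s$ means
evaluation at $(s,y_s)$.

We use three classical facts of filtering theory
\citep[Chapters 7 and 8]{LS}, which also underlie the stochastic localization of
\citet{Eldan}. One has $\av F_s=\EE[F\mid\cF_s]$. The innovation process
\begin{equation}\label{E:innovation}
W_s=(W_s^1,W_s^2,W_s^3)=B_s+\int_0^s(a-\av a_r)\,dr
\end{equation}
is a standard $(\cF_s)$-Brownian motion. Finally,
\begin{equation}\label{E:filter}
d\av F_s=\Cov_s(F,a)\,dW_s .
\end{equation}

For a matrix-valued process $\Theta$ put
$[\Theta]_S=\big\|(\int_0^S\|\Theta_s\|_{\rm HS}^2\,ds)^{1/2}\big\|_q$. The
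Burkholder--Davis--Gundy inequalities hold with constants independent of the
dimension \citep{KS}. Hence the It\^o integral of $\Theta$ over $[0,S]$ against a
Brownian motion has $L^q$ norm at most $C[\Theta]_S$. When that integral is a
martingale, its norm is also at least $C^{-1}[\Theta]_S$, by Doob's inequality.
In particular \eqref{E:filter} gives
\begin{equation}\label{E:covJ}
[\Cov(M,J)]_S\le[\Cov(J,a)]_S\le C\|J\|_q\qquad\text{for all }S .
\end{equation}

Let $K_s=(Q^{-1}+sI)^{-1}$. These matrices commute, $\frac{d}{ds}K_s=-K_s^2$, and
$sK_s$ increases from $0$ to $I$. As in \citet{EMZ}, we produce a Gaussian vector
by integrating a deterministic matrix against the Brownian motion that drives the
localization:
\begin{equation}\label{E:Z}
U_s=\int_0^sK_r\,dW_r^1,\qquad Z_s=(sK_s)^{-1}U_s\quad(0<s<\infty),\qquad
Z_\infty=U_\infty .
\end{equation}
The law of the process $(Z_s)$ does not depend on $(t,\eta)$, and $Z_s\to Z_\infty$
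in $L^q$. Since $\int_s^\infty K_r^2\,dr=K_s$,
\begin{equation}\label{E:law}
Z_\infty\text{ has law }\gamma,\quad\text{and its conditional law given }
\cF_s\text{ is }N(sK_sZ_s,K_s).
\end{equation}
If $\eta=0$ and $t\in\{0,1\}$, then $M$ has law $\gamma$. In that case
$\av M_s=K_sy_s^1$ and $\Cov_s(M,a)=(K_s,0,0)$, so that \eqref{E:filter} gives
\begin{equation}\label{E:ends}
U_s=\av M_s,\qquad Z_s=M+B_s^1/s,\qquad Z_\infty=M .
\end{equation}

Let $\theta\in[0,1]$ parametrize, with speed $3$, the polygonal line in the
$(t,\eta)$-plane with successive vertices $(0,0)$, $(0,1)$, $(1,1)$, $(1,0)$. Then
$\theta\mapsto Z_\infty(\theta)$ joins $X$ to $Y$ through vectors of law $\gamma$.
Two lemmas are needed to bound its speed. The second part of the first one is the
forward--backward decomposition of \citet{LZ}.

\begin{lemma}\label{L:mart}
Let $\Theta(s,y)$ be a smooth function with values in the $n\times(2n+1)$
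matrices. Write $\Theta_s=\Theta(s,y_s)$ and
$(\Div\Theta)_i=\sum_k\partial_{y_k}\Theta_{ik}$. Then
\begin{enumerate}
\item $\big\|\int_0^S\Theta_s\,(a-\av a_s)\,ds\big\|_q\le C[\Theta]_S$;
\item $\big\|\int_0^S\big((\Div\Theta)_s-s^{-1}\Theta_sB_s\big)\,ds\big\|_q\le C[\Theta]_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:innovation}, the integral in (i) is
$\int_0^S\Theta_s\,dW_s-\int_0^S\Theta_s\,dB_s$, both terms being limits in
probability of left Riemann sums. The first is an It\^o integral for $(\cF_s)$.
The second is an It\^o integral for the filtration generated by $\xi$ and $B$.
This proves (i).

For (ii), put $\hat B_r=B_{S-r}$. Given $\xi$ and $B_S$ this is a Brownian bridge,
so
$$
\tilde B_r=\hat B_r-\hat B_0+\int_0^r\frac{\hat B_v}{S-v}\,dv,\qquad 0\le r\le S,
$$
is a Brownian motion for the filtration generated by $\xi$ and $\hat B$. The
process $\Theta_{S-r}$ is adapted to that filtration. Hence the right Riemann sums
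of $\int_0^S\Theta_s\,dB_s$ converge to
$$
-\int_0^S\Theta_{S-r}\,d\hat B_r
=-\int_0^S\Theta_{S-r}\,d\tilde B_r+\int_0^Ss^{-1}\Theta_sB_s\,ds .
$$
The right sums minus the left sums converge to the covariation
$\int_0^S(\Div\Theta)_s\,ds$. The integral in (ii) therefore equals
$-\int_0^S\Theta_{S-r}\,d\tilde B_r-\int_0^S\Theta_s\,dB_s$, and each of these
terms has norm at most $C[\Theta]_S$.
\end{proof}

\begin{lemma}\label{L:derivative}
Let $\partial$, or a dot, denote the derivative in $t$ or in $\eta$, with $\xi$ and
$B$ fixed, and let $\Gamma=\Cov(M,\dot a)$. Then
\begin{equation}\label{E:derivative}
\begin{split}
\partial\big(M-\av M_s\big)={}&\dot M-\av{\dot M}_s
-s\Cov_s(M,a)\,(\dot a-\av{\dot a}_s)\\
&-s\,\Gamma_s(a-\av a_s)+s\big((\Div\Gamma)_s-s^{-1}\Gamma_sB_s\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Mark with a tilde the variables that are integrated in \eqref{E:bracket}. At
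$y=y_s$ the weight there is proportional to
$\exp(B_s\cdot\tilde a-s|\tilde a-a|^2/2)$. Consequently
$$
\partial\av M_s=\av{\dot M}_s+\Big\langle(\tilde M-\av M_s)
\big(B_s\cdot\tilde{\dot a}-s(\tilde a-a)\cdot(\tilde{\dot a}-\dot a)\big)\Big\rangle_s .
$$
Write $\tilde a-a=(\tilde a-\av a_s)-(a-\av a_s)$, do the same for $\dot a$, and
expand the product. The last bracket becomes
$$
\Gamma_sB_s+s\,\Gamma_s(a-\av a_s)+s\Cov_s(M,a)(\dot a-\av{\dot a}_s)
-s\Big\langle(\tilde M-\av M_s)\,(\tilde a-\av a_s)\cdot(\tilde{\dot a}-\av{\dot a}_s)\Big\rangle_s .
$$
The third moment that appears here is $(\Div\Gamma)_s$, because
$\partial_{y_k}\av F=\Cov(F,a_k)$.
\end{proof}

\begin{proposition}\label{P:curve}
For every $s\in(0,\infty]$ the process $\theta\mapsto Z_s(\theta)$ has a version
with absolutely continuous paths, and
$$
\EE\int_0^1|\partial_\theta Z_s(\theta)|^q\,d\theta\le C\,\EE|J|^q .
$$
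\end{proposition}

\begin{proof}
Suppose first that $s<\infty$. Put $w=\|J\|_q$ and $L_r=(sK_s)^{-1}rK_r$ for
$0\le r\le s$. Then $0\le L_r\le I$, $L_0=0$ and $L_s=I$. By \eqref{E:innovation}
and \eqref{E:Z}, the vector $Z_s$ is a smooth function of $(t,\eta)$, with
$$
\partial Z_s=\int_0^sr^{-1}L_r\,\partial\big(M-\av M_r\big)\,dr .
$$
We insert \eqref{E:derivative}. Since $\dot a$ is either $(D,0,0)$ or $(0,J)$,
we have $[L\Gamma]_s\le Cw$ by \eqref{E:covJ}. Lemma \ref{L:mart} shows that the
second line of \eqref{E:derivative} contributes at most $Cw$ to
$\|\partial Z_s\|_q$.

For the derivative in $\eta$ we have $\dot M=0$. The first line of
\eqref{E:derivative}, at time $r$, is then
$-r\eta\Cov_r(M,J)(J-\av J_r)=-r\,\Gamma_r(a-\av a_r)$, which is a term of the kind
just treated. Thus
\begin{equation}\label{E:eta}
\|\partial_\eta Z_s\|_q\le Cw .
\end{equation}

Consider now the derivative in $t$, at $\eta=1$. With $V=\Cov(M,M)$, the first line
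of \eqref{E:derivative} is $(I-rV_r)(D-\av D_r)$. Since
$\frac{d}{dr}(rK_r)=K_r(I-rK_r)$, we have
$$
r^{-1}L_r(I-rV_r)=L_r(K_r-V_r)+\frac{dL_r}{dr}.
$$
The vector $D-\av D_r$ is the second block of $a-\av a_r$. By Lemma
\ref{L:mart}(i), the term $L_r(K_r-V_r)$ contributes at most $C[K-V]_s$. The other
term gives
$$
\int_0^s\frac{dL_r}{dr}\,(D-\av D_r)\,dr=D-\av D_s+\int_0^sL_r\Cov_r(D,a)\,dW_r,
$$
whose norm is at most $Cw$ by \eqref{E:covJ}. Therefore
\begin{equation}\label{E:t}
\|\partial_tZ_s\|_q\le Cw+C[K-V]_s\qquad\text{when }\eta=1 .
\end{equation}

It remains to bound $[K-V]_s$. For $s\le S<\infty$ let $\phi(t)=\|U_S-M\|_q$,
evaluated at $(t,1)$; this is a bounded function of $t$. The martingale
$U_r-\av M_r$ starts from $0$, its integrand against $dW^1$ is $K-V$, and its value
at time $S$ is $\EE[U_S-M\mid\cF_S]$. Hence
\begin{equation}\label{E:KV}
[K-V]_s\le[K-V]_S\le C\phi(t).
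\end{equation}
Recall that $U_S=SK_SZ_S$ with $0\le SK_S\le I$. We integrate \eqref{E:eta} from
$(0,0)$ to $(0,1)$ and \eqref{E:t} from $(0,1)$ to $(t,1)$, both at time $S$.
Together with \eqref{E:KV} this gives
$$
\phi(t)\le\epsilon_S+Cw+C\int_0^t\phi(t')\,dt',\qquad
\epsilon_S=\|K_S(SX+B_S^1)-X\|_q .
$$
By Gronwall's lemma, $\phi\le C(w+\epsilon_S)$. Since $\epsilon_S\to0$ as
$S\to\infty$, we deduce from \eqref{E:KV} that $[K-V]_s\le Cw$. With \eqref{E:eta}
and \eqref{E:t}, this proves the proposition for $s<\infty$.

Finally, along a sequence $s\to\infty$ the derivatives $\partial_\theta Z_s$
converge weakly in $L^q(\PP\otimes d\theta)$ to some $Z'$, which obeys the same
bound. For each $\theta$ we get $Z_\infty(\theta)=X+\int_0^\theta Z'$ almost
surely, and the right-hand side is the required version.
\end{proof}

\section{Approximability results}\label{S:approx}

We stay in $\RR^n$, with the notation of Section \ref{S:interp}, until the end of
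the proof of Proposition \ref{P:coupling}. Fix $1<p<\infty$ and put
$\beta=p^{1/3}$ and $\alpha=\beta^2$, with conjugate exponents $\beta'$ and
$\alpha'$. From now on $C$ depends only on $p$.

Let $0\le f\in L^\alpha(\gamma)$. For $s>0$ define
$$
\cP_sf(z)=\int f\,dN(sK_sz,K_s),\qquad X_s=X+B_s^1/s,
$$
$$
f^*=\sup_{s>0}\big(\cP_s(f^\beta)(X_s)\big)^{1/\beta},\qquad
\Psi(s)=\EE\big[\cP_sf(X_s)^\alpha\big].
$$
These objects do not involve $Y$, $\zeta$ or $\theta$. By \eqref{E:law} and
\eqref{E:ends}, the processes $\cP_sf(X_s)$ and $\cP_s(f^\beta)(X_s)$ are
martingales, closed by $f(X)$ and $f(X)^\beta$. Jensen's inequality and Doob's
inequality in $L^{\alpha/\beta}$ show that
\begin{equation}\label{E:doob}
\Psi\text{ is nondecreasing},\qquad 0\le\Psi\le\|f\|_\alpha^\alpha,\qquad
\|f^*\|_\alpha\le C\|f\|_\alpha .
\end{equation}

The next lemma estimates the average of $f$ along a curve that moves an event $A$
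by at most $\delta$. Apart from a maximal function, it involves only increments of
$\Psi$, with weights that decay away from the time $\delta^{-2}$. This is what will
allow us to sum over $\delta$.

\begin{lemma}[One scale]\label{L:scale}
Let $A$ be an event and $\delta>0$. Suppose that $|Y-X|\le\delta$ and
$\zeta=\delta\one_A$. Put $\sigma=\delta^{-2}$, fix $(t,\eta)$ with $\eta>0$, and
for $\Lambda>0$ let
$$
O=\big\{|Z_\sigma-y_\sigma^1/\sigma|\le(\Lambda+1)\delta\big\}.
$$
Then, with a constant $C_\Lambda$ depending only on $p$ and $\Lambda$,
$$
\EE\big[\one_{A\cap O}f(Z_\infty)\big]\le C_\Lambda\,\EE[\one_Af^*]
+\frac{C\,\PP(A)^{1/\alpha'}}{\sqrt\eta}\sum_{l\ge1}2^{-l/2}
\big(\Psi(4^l\sigma)-\Psi(\sigma)\big)^{1/\alpha}.
$$
\end{lemma}

\begin{proof}
By \eqref{E:law}, the continuous martingale
$f_s=\EE[f(Z_\infty)\mid\cF_s]=\cP_sf(Z_s)$, $s>0$, is a functional of $W^1$ alone,
and $\EE f_s^\alpha=\Psi(s)$. Let $\nu_s=\PP(A\mid\cF_s)$ and
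$$
\tau=\inf\{s\ge\sigma:\ \nu_s\ge1/2\}.
$$
Since $y_s^3/s\to\eta\delta\one_A$, we have $\nu_s\to\one_A$ almost surely. In
particular $\tau<\infty$ almost surely on $A$. As $O\in\cF_\sigma$ and $f\ge0$,
optional stopping gives
\begin{equation}\label{E:stop}
\EE\big[\one_{A\cap O}f(Z_\infty)\big]\le\EE\big[\one_{O\cap\{\tau<\infty\}}f_\tau\big]
\le2\,\EE\big[\one_{O\cap\{\tau<\infty\}}\nu_\tau f_\tau\big]
=2\,\EE\big[\one_{A\cap O}f_\tau\big].
\end{equation}
Put $H_l=\sup_{\sigma\le s\le4^l\sigma}(f_s-2f_\sigma)_+$. On $\{\tau<\infty\}$,
\begin{equation}\label{E:split}
f_\tau\le2f_\sigma+\sum_{l\ge1}\one_{\{\tau\ge4^{l-1}\sigma\}}H_l .
\end{equation}

We first estimate $f_\sigma$. Since $y^1_\sigma/\sigma-X_\sigma=tD$, we have
$|Z_\sigma-X_\sigma|\le(\Lambda+2)\delta$ on $O$. Using $\sigma K_\sigma\le I$, we
find
$$
\big|K_\sigma^{-1/2}\,\sigma K_\sigma(Z_\sigma-X_\sigma)\big|^2
\le\sigma|Z_\sigma-X_\sigma|^2\le(\Lambda+2)^2 .
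$$
So the density of $N(\sigma K_\sigma Z_\sigma,K_\sigma)$ with respect to
$N(\sigma K_\sigma X_\sigma,K_\sigma)$ has norm at most
$\exp\big((\beta'-1)(\Lambda+2)^2/2\big)$ in $L^{\beta'}$ of the latter measure.
By H\"older's inequality,
\begin{equation}\label{E:harnack}
f_\sigma\le C_\Lambda f^*\qquad\text{on }O .
\end{equation}

Next we estimate $H_l$. For $x,z\ge0$ one has
$$
(z-2x)_+^\alpha\le C\big(z^\alpha-x^\alpha-\alpha x^{\alpha-1}(z-x)\big).
$$
Indeed, by homogeneity it suffices to take $x=1$ and $z\ge2$, where the bracket is
positive and asymptotic to $z^\alpha$. We apply this with $x=f_\sigma$ and
$z=f_{4^l\sigma}$; the linear term has mean zero. Doob's inequality for the
submartingale $(f_s-2f_\sigma)_+$, $s\ge\sigma$, then gives
\begin{equation}\label{E:H}
\|H_l\|_\alpha^\alpha\le C\big(\Psi(4^l\sigma)-\Psi(\sigma)\big).
\end{equation}

Finally we show that large values of $\tau$ contribute little. Let $l\ge2$ and
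$\ell=(4^{l-1}-1)\sigma$. Let $\Delta W$ and $\Delta B$ be the increments of $W^3$
and $B^3$ over $[\sigma,4^{l-1}\sigma]$. On $A\cap\{\tau\ge4^{l-1}\sigma\}$,
formula \eqref{E:innovation} gives
$$
\Delta W-\Delta B=\eta\delta\int_\sigma^{4^{l-1}\sigma}(1-\nu_s)\,ds
\ge\frac{\eta\delta\ell}{2}.
$$
Both increments have law $N(0,\ell)$. Moreover $\Delta W$ is independent of $H_l$,
which is a functional of $W^1$, and $\Delta B$ is independent of $A$. Hence
\begin{align*}
\EE\big[\one_{A\cap\{\tau\ge4^{l-1}\sigma\}}H_l\big]
&\le\frac{2}{\eta\delta\ell}\Big(\|\one_A\|_{\alpha'}\|H_l\,\Delta W\|_\alpha
+\|\one_A\,\Delta B\|_{\alpha'}\|H_l\|_\alpha\Big)\\
&\le\frac{C}{\eta\delta\sqrt\ell}\,\PP(A)^{1/\alpha'}\|H_l\|_\alpha .
\end{align*}
Here $\delta\sqrt\ell\ge2^{l-2}$. For every $l\ge1$ the left-hand side is also at
most $\PP(A)^{1/\alpha'}\|H_l\|_\alpha$. Taking the geometric mean of the two
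bounds, and using $\eta\le1$ when $l=1$, we obtain
\begin{equation}\label{E:late}
\EE\big[\one_{A\cap\{\tau\ge4^{l-1}\sigma\}}H_l\big]
\le C\eta^{-1/2}2^{-l/2}\,\PP(A)^{1/\alpha'}\|H_l\|_\alpha,\qquad l\ge1 .
\end{equation}
The lemma follows from \eqref{E:stop}--\eqref{E:late}.
\end{proof}

\begin{proposition}[All scales]\label{P:coupling}
There is $\Lambda$, depending only on $p$, with the following property. Let
$0\le h\in L^p(\gamma)$ be Borel, and let $v_1,\dots,v_k\in C^1(\RR^n)$ satisfy
$|\nabla v_i|\le1+h$ everywhere. Put
$$
R=\Big\{(x,y):\ \max_i|v_i(x)-v_i(y)|>4\Lambda|x-y|\Big\}.
$$
Then $\pi(R)\le C\int h^p\,d\gamma$ for every probability measure $\pi$ whose two
marginals are $\gamma$.
\end{proposition}

\begin{proof}
Since $R$ is symmetric, we may assume that $\pi$ is symmetric. Let $(X,X')$ have
law $\pi$, and let $B$ be independent of this pair. For $j\in\ZZ$ put
$\delta_j=2^j$, $\sigma_j=4^{-j}$ and
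$$
A_j=\big\{(X,X')\in R,\ \delta_j/2<|X-X'|\le\delta_j\big\},\qquad m_j=\PP(A_j).
$$
The events $A_j$ are disjoint, and $m:=\sum_jm_j=\pi(R)$. Let $Y_j=X'$ on $A_j$
and $Y_j=X$ elsewhere. By symmetry $X$ and $X'$ have the same distribution on
$A_j$, so $Y_j$ has law $\gamma$. We apply Section \ref{S:interp} to $X$, $Y_j$ and
$\zeta=\delta_j\one_{A_j}$, with the same $B$ for every $j$. Call $Z^j_s(\theta)$
the resulting processes and $O_j(\theta)$ the events of Lemma \ref{L:scale}.

Since $|J|\le\sqrt2\,\delta_j\one_{A_j}$, Proposition \ref{P:curve} with $q=\beta'$
gives
$$
\EE\int_0^1\Big(|\partial_\theta Z^j_\infty|^{\beta'}
+|\partial_\theta Z^j_{\sigma_j}|^{\beta'}\Big)\,d\theta\le C_0\,\delta_j^{\beta'}m_j,
$$
where $C_0$ depends only on $p$. We define $\Lambda=(2C_0)^{1/\beta'}$. By Markov's
inequality there is an event $A_j'\subset A_j$, with $\PP(A_j')\ge m_j/2$, on which
the integral in $\theta$ is at most $(\Lambda\delta_j)^{\beta'}$.

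Let $f=h^\beta$, so that $\|f\|_\alpha^\alpha=\int h^p\,d\gamma$. On $A_j'$ we
integrate along the curve $Z^j_\infty$ and obtain
$$
2\Lambda\delta_j<\max_i|v_i(X)-v_i(Y_j)|
\le\int_0^1\big(1+h(Z^j_\infty)\big)|\partial_\theta Z^j_\infty|\,d\theta
\le\Lambda\delta_j\Big(1+\Big(\int_0^1f(Z^j_\infty)\,d\theta\Big)^{1/\beta}\Big).
$$
Thus $\int_0^1f(Z^j_\infty)\,d\theta\ge1$ on $A_j'$. On the same event the curve
$Z^j_{\sigma_j}$ has length at most $\Lambda\delta_j$, and it starts from
$X_{\sigma_j}$ by \eqref{E:ends}. Since $y^1_{\sigma_j}/\sigma_j$ is within
$\delta_j$ of $X_{\sigma_j}$, it follows that $A_j'\subset O_j(\theta)$ for every
$\theta$. Therefore
$$
\frac{m_j}{2}\le\int_0^1\EE\big[\one_{A_j\cap O_j(\theta)}f(Z_\infty^j(\theta))\big]\,d\theta .
$$
Along the polygonal line we have $\int_0^1\eta^{-1/2}\,d\theta=5/3$. So Lemma
\ref{L:scale} gives
$$
m_j\le C\,\EE[\one_{A_j}f^*]
+C\,m_j^{1/\alpha'}\sum_{l\ge1}2^{-l/2}\big(\Psi(4^{l-j})-\Psi(4^{-j})\big)^{1/\alpha}.
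$$
Neither $f^*$ nor $\Psi$ depends on $j$, and
$\sum_j\big(\Psi(4^{l-j})-\Psi(4^{-j})\big)\le l\,\|f\|_\alpha^\alpha$ by
\eqref{E:doob}. Summing over $j$ and using H\"older's inequality, we arrive at
$$
m\le C\,m^{1/\alpha'}\Big(\|f^*\|_\alpha
+\|f\|_\alpha\sum_{l\ge1}2^{-l/2}l^{1/\alpha}\Big)\le C\,m^{1/\alpha'}\|f\|_\alpha .
$$
Since $m$ is finite, $m\le C\|f\|_\alpha^\alpha$.
\end{proof}

We now return to the space $E$. To pass from couplings to exceptional sets we use
the duality theorem of \citet{Kellerer}. For a Borel probability measure $\gamma$
on a Polish space $E$ and a Borel set $R\subset E\times E$, it states that
$$
\sup_\pi\pi(R)=\inf\big\{\gamma(S_1)+\gamma(S_2):\
R\subset(S_1\times E)\cup(E\times S_2)\big\},
$$
where $\pi$ ranges over the couplings of $\gamma$ with itself and $S_1,S_2$ are
Borel. It has the following consequence:
\begin{equation}\label{E:kellerer}
\begin{gathered}
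\text{if $\pi(R)\le m$ for all couplings $\pi$, then there is a Borel set $S$}\\
\text{with $\gamma(S)\le2m$ such that $(x,y)\notin R$ for all $x,y\notin S$.}
\end{gathered}
\end{equation}
For $m>0$ take $S=S_1\cup S_2$. For $m=0$ take the upper limit of a sequence of
such sets with summable measures.

\begin{proof}[Proof of Theorem \ref{T:truncation}]
Put $v_i=\varphi_i\circ u/\lambda$ and $h=(g/\lambda-1)_+$, so that
$|\nabla v_i|\le1+h$ almost everywhere. Let $\Pi_n$ be the projection on the first
$n$ coordinates, $\gamma_n=(\Pi_n)_\#\gamma$, and $\EE_n$ the conditional
expectation given $\Pi_n$. (If $E$ has finite dimension, take for $\Pi_n$ the
identity.) For $v\in L^p(\gamma)$ define on the range of $\Pi_n$ the smooth function
$$
v^{(n)}(x)=\int(\EE_nv)\big(e^{-1/n}x+\sqrt{1-e^{-2/n}}\,z\big)\,d\gamma_n(z).
$$
The maps $v\mapsto v^{(n)}\circ\Pi_n$ are contractions of $L^p(\gamma)$, and they
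converge strongly to the identity. Moreover $\nabla\EE_nv_i=\EE_n\Pi_n\nabla v_i$,
so that $|\nabla v_i^{(n)}|\le1+h^{(n)}$ everywhere. We pass to a subsequence along
which $v_i^{(n)}\circ\Pi_n\to v_i$ almost everywhere for every $i$. Consider
\begin{align*}
R&=\big\{(x,y):\ d(u(x),u(y))>4\Lambda\lambda|x-y|\big\},\\
R_n&=\Big\{(x,y):\ \max_{i\le n}\big|v_i^{(n)}(\Pi_nx)-v_i^{(n)}(\Pi_ny)\big|
>4\Lambda|\Pi_nx-\Pi_ny|\Big\}.
\end{align*}
Let $\pi$ be a coupling of $\gamma$ with itself. By \eqref{E:def}, $\pi$-almost
every point of $R$ lies in $R_n$ for all large $n$ in the subsequence. Fatou's
lemma and Proposition \ref{P:coupling} give
$$
\pi(R)\le\liminf_n\pi(R_n)\le C\int h^p\,d\gamma ,
$$
and \eqref{E:kellerer} provides the set $S_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pointwise}]
(i) Apply Theorem \ref{T:truncation} with the exponent $r=(1+p)/2$, and set
$$
G(x)=C_r\sup\{2^{k+1}:\ k\in\ZZ,\ x\in S_{2^k}\},\qquad\sup\emptyset=0 .
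$$
Then
$$
\int G^p\,d\gamma\le C\sum_k2^{kp}\gamma(S_{2^k})
\le C\int g^r\sum_{2^k<g}2^{k(p-r)}\,d\gamma\le C\int g^p\,d\gamma .
$$
Let $S=\{G=\infty\}$, and take $x,y\notin S$ with $|x-y|<\infty$. Whenever
$C_r2^k\ge\max(G(x),G(y))$, neither point lies in $S_{2^k}$, and so
$d(u(x),u(y))\le C_r2^k|x-y|$. The infimum of these numbers $C_r2^k$ is
$\max(G(x),G(y))$, which proves \eqref{E:hajlasz}.

(ii) Let $v=\varphi\circ u$ with $\varphi$ bounded and $1$-Lipschitz, and let $e$
be a unit vector with finitely many nonzero coordinates. Translations along $e$
preserve null sets, so
$$
|v(x+\epsilon e)-v(x)|\le\epsilon\,\big(G(x)+G(x+\epsilon e)\big)
\qquad\text{for a.e. }x .
$$
Since $p>1$, the functions $G(\cdot+\epsilon e)$ converge to $G$ in $L^1(\gamma)$.
Integrating the difference quotient against a test function $\psi$ and letting
$\epsilon\to0$, we obtain
$$
\Big|\int v\,\Big(\partial_e\psi-\psi\sum_kc_k^{-1}e_kx_k\Big)\,d\gamma\Big|
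\le2\int G|\psi|\,d\gamma .
$$
Hence $v$ has a weak derivative along $e$, bounded by $2G$. This derivative is
linear in $e$, and a countable dense set of directions gives $|\nabla v|\le2G$.
It remains to take for the $\varphi_i$ the functions $\min(d(\cdot,z_k),l)$, where
$(z_k)$ is dense in $\cN$ and $l\in\mathbb N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:lebesgue}]
Replacing the $\varphi_i$ by their truncations at all integer heights, we may
assume that they are bounded. Theorem \ref{T:pointwise}, applied to $N(0,kI)$,
gives functions $G_k$ that satisfy \eqref{E:hajlasz} and
$$
\int G_k^p\,e^{-|x|^2/(2k)}\,dx\le C_p^p\int g^p\,dx .
$$
A subsequence converges weakly in $L^p_{\rm loc}$ to a function $G$ with
$\|G\|_{L^p(dx)}\le C_p\|g\|_{L^p(dx)}$. By Mazur's lemma, suitable convex
combinations converge to $G$ almost everywhere. Thus $G$ satisfies
\eqref{E:hajlasz} outside a null set.
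\end{proof}

\section{Application to flows}

Once Theorem \ref{T:pointwise} is available, Theorem \ref{T:flows} follows from the
logarithmic estimate of \citet{CDL}.

\begin{proof}[Proof of Theorem \ref{T:flows}]
Define the Borel function
$$
\omega_t(x,y)=\frac{|b_t(x)-b_t(y)|}{|x-y|}\quad\text{if }0<|x-y|<\infty,
\qquad\omega_t(x,y)=0\quad\text{otherwise}.
$$
For a.e.\ $t$, Theorem \ref{T:pointwise} applies to $b_t$ with the gradient bound
$\|Db_t\|$. Hence, if the two marginals of a measure $\mu$ on $E\times E$ have
densities of norm at most $\kappa$ in $L^{p'}(\gamma)$, H\"older's inequality gives
\begin{equation}\label{E:omega}
\int\omega_t\,d\mu\le C\kappa\,\big\|\,\|Db_t\|\,\big\|_p .
\end{equation}
Note also that
$\int\!\int_0^T|b_t(\Phi_t)|\,dt\,d\gamma\le\kappa\int_0^T\|b_t\|_p\,dt<\infty$.
So, outside a null set $S_0$, the curve $t\mapsto\Phi_t(x)-x$ is absolutely
continuous in $\ell^2$, with derivative $b_t(\Phi_t(x))$.

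(i) Let $R$ be the set of pairs $(x,y)$ such that
$\int_0^T\omega_t(\Phi_t(x),\Phi_t(y))\,dt>L$. By \eqref{E:omega} and Markov's
inequality, $\pi(R)\le C\kappa I/L$ for every coupling $\pi$ of $\gamma$ with
itself. Let $S$ be the union of $S_0$ and of the set given by \eqref{E:kellerer},
and take $x,y\notin S$. If $|x-y|<\infty$, the function
$z(t)=|\Phi_t(x)-\Phi_t(y)|$ satisfies
$|z'|\le\omega_t(\Phi_t(x),\Phi_t(y))\,z$ almost everywhere, and Gronwall's lemma
gives both bounds. If $|x-y|=\infty$, then $z\equiv\infty$.

(ii) For a.e.\ $x$, the function $z(t)=|\Phi_t(x)-\bar\Phi_t(x)|$ is absolutely
continuous, vanishes at $t=0$, and satisfies
$$
\frac{d}{dt}\log\Big(1+\frac{z}{\varepsilon}\Big)
\le\omega_t\big(\Phi_t(x),\bar\Phi_t(x)\big)
+\frac{|b_t-\bar b_t|(\bar\Phi_t(x))}{\varepsilon}.
$$
We integrate in $t$ and $x$, and use \eqref{E:omega} to obtain
$$
\int\log\Big(1+\varepsilon^{-1}\sup_t|\Phi_t-\bar\Phi_t|\Big)\,d\gamma
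\le C\kappa I+\kappa .
$$
By concavity, $\log(1+z/\varepsilon)\ge\min(1,z)\log(1+1/\varepsilon)$, which gives
the estimate. Uniqueness follows by taking $\bar b=b$ and letting
$\varepsilon\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Acerbi and Fusco(1984)]{AcerbiFusco}
E.~Acerbi and N.~Fusco. Semicontinuity problems in the calculus of variations.
\emph{Arch. Rational Mech. Anal.} 86 (1984), 125--145.

\bibitem[Ambrosio(1990)]{Ambrosio90}
L.~Ambrosio. Metric space valued functions of bounded variation.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 17 (1990), 439--478.

\bibitem[Ambrosio et~al.(2018)]{ABT}
L.~Ambrosio, E.~Bru\`e and D.~Trevisan. Lusin-type approximation of Sobolev by
Lipschitz functions, in Gaussian and $\mathrm{RCD}(K,\infty)$ spaces.
\emph{Adv. Math.} 339 (2018), 426--452.

\bibitem[Ambrosio and Figalli(2009)]{AF}
L.~Ambrosio and A.~Figalli. On flows associated to Sobolev vector fields in Wiener
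spaces: an approach \`a la DiPerna--Lions. \emph{J. Funct. Anal.} 256 (2009),
179--214.

\bibitem[Ambrosio and Trevisan(2014)]{AT}
L.~Ambrosio and D.~Trevisan. Well-posedness of Lagrangian flows and continuity
equations in metric measure spaces. \emph{Anal. PDE} 7 (2014), 1179--1234.

\bibitem[Bogachev(1998)]{Bogachev}
V.~I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.

\bibitem[Brenier(1989)]{Brenier}
Y.~Brenier. The least action principle and the related concept of generalized flows
for incompressible perfect fluids. \emph{J. Amer. Math. Soc.} 2 (1989), 225--255.

\bibitem[Crippa and De~Lellis(2008)]{CDL}
G.~Crippa and C.~De~Lellis. Estimates and regularity results for the
DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008), 15--46.

\bibitem[Eldan(2013)]{Eldan}
R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic
localization scheme. \emph{Geom. Funct. Anal.} 23 (2013), 532--569.

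\bibitem[Eldan et~al.(2020)]{EMZ}
R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative
bounds via martingale embedding. \emph{Ann. Probab.} 48 (2020), 2494--2524.

\bibitem[Haj\l asz(1996)]{Hajlasz}
P.~Haj\l asz. Sobolev spaces on an arbitrary metric space.
\emph{Potential Anal.} 5 (1996), 403--415.

\bibitem[Heinonen et~al.(2001)]{HKST}
J.~Heinonen, P.~Koskela, N.~Shanmugalingam and J.~T. Tyson. Sobolev classes of
Banach space-valued functions and quasiconformal mappings.
\emph{J. Anal. Math.} 85 (2001), 87--139.

\bibitem[Kallenberg and Sztencel(1991)]{KS}
O.~Kallenberg and R.~Sztencel. Some dimension-free features of vector-valued
martingales. \emph{Probab. Theory Related Fields} 88 (1991), 215--247.

\bibitem[Kellerer(1984)]{Kellerer}
H.~G. Kellerer. Duality theorems for marginal problems.
\emph{Z. Wahrsch. Verw. Gebiete} 67 (1984), 399--432.

\bibitem[Liptser and Shiryaev(2001)]{LS}
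R.~S. Liptser and A.~N. Shiryaev. \emph{Statistics of Random Processes I}, second
edition. Springer, 2001.

\bibitem[Liu(1977)]{Liu}
F.-C. Liu. A Luzin type property of Sobolev functions.
\emph{Indiana Univ. Math. J.} 26 (1977), 645--651.

\bibitem[Lyons and Zheng(1988)]{LZ}
T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a
Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988),
249--271.

\bibitem[Pisier(1986)]{Pisier}
G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In
\emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986,
167--241.

\bibitem[Reshetnyak(1997)]{Reshetnyak}
Yu.~G. Reshetnyak. Sobolev-type classes of functions with values in a metric space.
\emph{Siberian Math. J.} 38 (1997), 567--583.

\bibitem[Shaposhnikov(2021)]{Shaposhnikov}
A.~Shaposhnikov. A note on Lusin-type approximation of Sobolev functions on
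Gaussian spaces. \emph{J. Funct. Anal.} 280 (2021).

\bibitem[Shnirelman(1994)]{Shnirelman}
A.~I. Shnirelman. Generalized fluid flows, their approximation and applications.
\emph{Geom. Funct. Anal.} 4 (1994), 586--620.

\end{thebibliography}

\end{document}
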